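\documentclass[11pt,reqno]{amsart}
\usepackage[text={140mm,215mm},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{examp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\sO}{\mathcal O}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Conn}{\mathrm{Conn}}
\newcommand{\bV}{\mathbb V}

\begin{document}
\title[A Simpson correspondence without nilpotence]{On a Simpson correspondence without nilpotence in positive characteristic}
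\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of any dimension in characteristic $p$ which lifts modulo $p^2$. We construct an equivalence between Higgs bundles and flat bundles on $X$ in which neither the Higgs field nor the $p$-curvature has to be nilpotent. It applies to objects of rank at most $r$, where $p>r(r+2)$, whose limit under the scaling action is periodic for the Higgs--de Rham flow. The equivalence preserves this limit and, under a slightly stronger explicit bound on $p$, all cohomology groups. The main new idea is that the Hodge filtration on a truncated noncommutative deformation algebra splits multiplicatively. We deduce that the eigenforms of such Higgs fields are closed, and that the Deligne--Illusie theorem holds for de Rham complexes twisted by global $1$-forms. The statement is false without periodicity.
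\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a connected smooth polarized projective variety over an algebraically closed field $k$. By a \emph{$\lambda$-connection} we mean a vector bundle $V$ together with a $k$-linear map $\nabla:V\to V\otimes\Omega_X$ such that
\[
\nabla(fv)=f\nabla v+\lambda v\otimes df,\qquad \nabla^2=0 .
\]
The cases $\lambda=0$ and $\lambda=1$ are Higgs bundles and flat bundles. Over $\mathbb C$, the Simpson correspondence \cite{Si92} identifies flat bundles with semistable Higgs bundles having vanishing Chern classes, and it identifies their cohomology groups. Its proof is analytic.

One link between the two sides exists in every characteristic. A Griffiths transverse filtration $\Fil$ of $(V,\nabla)$ has a graded Higgs sheaf $\Gr_\Fil V$, and $\Fil$ is called \emph{gr-semistable} when this Higgs sheaf is slope semistable.

\begin{thm}[Simpson {\cite[Theorem 2.5]{Si10}}, Lan--Sheng--Yang--Zuo {\cite[Theorem A.4]{LSZ19}}, Langer {\cite[Theorem 5.5]{La14}}]\label{thm_fil}
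Every semistable $\lambda$-connection has a gr-semistable filtration.
\end{thm}

The sum of the stable factors of $\Gr_\Fil V$ represents the \emph{limit} of $(V,t\nabla)$ as $t\to0$. Sheng, Sun and Wang \cite{SSW} determined when $\Fil$ can be made compatible with an orthogonal or symplectic form. Their motivation was nonabelian Hodge theory in characteristic $p$, where Theorem \ref{thm_fil} supplies one half of each step of the Higgs--de Rham flow \cite{LSZ19}. The other half is the inverse Cartier transform of Ogus and Vologodsky \cite{OV}, which exists when $X$ lifts to $W_2(k)$.

That transform only relates \emph{nilpotent} Higgs fields to connections with \emph{nilpotent} $p$-curvature. On curves, nilpotence was removed by Groechenig \cite{Gr}, Chen--Zhu \cite{CZ} and de Cataldo--Groechenig--Zhang \cite{CGZ}, and on abelian varieties by Hao \cite{Hao}. The method is to split the Azumaya algebra of differential operators on spectral covers. On a general variety of higher dimension it meets an obstruction in the Brauer group. This leaves the following question.

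\begin{ques}\label{ques}
On an arbitrary $W_2(k)$-liftable variety, is there a correspondence between Higgs bundles and flat bundles which requires no nilpotence?
\end{ques}

We look for a correspondence which preserves the limit. Over $\mathbb C$ and on curves, a model is the conformal limit of Collier and Wentworth \cite{CW}, which identifies the Higgs bundles and the flat bundles having a given stable limit. In characteristic $p$ some condition on the limit is needed.

\begin{examp}\label{ex_intro}
For every odd $p$ there are a variety $X$ which lifts to $W(k)$ and a line bundle $L$ of order $p$ on $X$ which has no integrable connection (see \S\ref{subsect_ex}). The Higgs bundle $(L,0)$ is stable and numerically trivial, but no flat bundle has it as a limit.
\end{examp}

The Higgs--de Rham flow sends this $L$ to $\sO_X$ and never returns to it. We therefore consider $\lambda$-connections with \emph{periodic limit}, meaning that the stable factors of $\Gr_\Fil V$ are periodic for the flow (Definition \ref{defn_limit}). This is a condition on the limit alone. For instance, let $(S,\theta)$ be a stable periodic Higgs bundle. Then every integrable Higgs field $\theta+\eta$ on $S$, where $\eta$ does not lower the grading, has limit $(S,\theta)$, whatever its characteristic polynomial is.

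Let $\Conn^{\rm per}_{\lambda,r}$ be the category of $\lambda$-connections of rank at most $r$ with periodic limit. Its morphisms are all horizontal maps, with no filtration taken into account. Our main result is the following.

\begin{thm}[Theorem \ref{thm_main}]\label{thm_intro}
Suppose that $k$ has characteristic $p>r(r+2)$ and that $X$ lifts to $W_2(k)$. Then there is a $k$-linear equivalence of categories
\[
\Conn^{\rm per}_{0,r}\ \simeq\ \Conn^{\rm per}_{1,r}
\]
which preserves ranks, limits and short exact sequences. Corresponding objects $(E,\theta)$ and $(V,\nabla)$ are the fibers at $0$ and $1$ of a family of $\lambda$-connections over the affine line.

If $p\geq r(r+n)+n$, where $n=\max(2,\dim X)$, the equivalence can be chosen so that there are functorial isomorphisms
\[
H^i_{\rm Dol}(X,E,\theta)\cong H^i_{\rm dR}(X,V,\nabla)\qquad\text{for all } i.
\]
\end{thm}

The bounds involve no invariant of $X$ other than its dimension. Two consequences extend results of Deligne and Illusie \cite{DI}.

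\begin{cor}[Corollaries \ref{cor_closed} and \ref{cor_twisted}]
Suppose that $X$ lifts to $W_2(k)$.
\begin{enumerate}
\item If $p>r(r+2)$, the multivalued eigenforms of a rank $r$ Higgs bundle with periodic limit are closed.
\item If $p>2\max(2,\dim X)$, the complexes $(\Omega_X^\bullet,d+\omega\wedge)$ and $(\Omega_X^\bullet,\omega\wedge)$ have isomorphic hypercohomology for every $\omega\in H^0(X,\Omega_X)$.
\end{enumerate}
\end{cor}

\begin{rem}
Theorem \ref{thm_intro} answers Question \ref{ques} for periodic limits only, and by Example \ref{ex_intro} it does not extend to all limits. The equivalence depends on choices. We do not claim that it respects tensor products or Hitchin morphisms, nor that the bounds on $p$ are sharp.
\end{rem}

The proof describes both categories by representations of the same quiver, subject to de Rham relations or to Dolbeault relations. The latter are the leading terms of the former. After long paths are discarded we obtain finite dimensional algebras $\Lambda_1$ and $\Lambda_0$, and the inverse Cartier transform shows that they are isomorphic up to a Frobenius twist. Comparing their dimensions gives $\Gr\Lambda_1=\Lambda_0$, as in the argument of \cite{DI}. Comparing the dimensions of their \emph{automorphism groups} gives more: the filtered algebra $\Lambda_1$ is isomorphic to $\Gr\Lambda_1$. The representations of interest are not nilpotent, so they are not modules over these algebras. Nevertheless, Griffiths transversality forces every discarded path that enters the comparison to act by zero.

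In \S\ref{sect_pre} we fix notation and prove a splitting criterion. The quiver is constructed in \S\ref{sect_quiver}, and the splitting of $\Lambda_1$ is proved in \S\ref{sect_split}. The main theorem and its applications are in \S\ref{sect_main}.

\section{Preliminaries}\label{sect_pre}

From now on $k$ has odd characteristic $p$, a lifting of $X$ to $W_2(k)$ is fixed, and $r$ is a positive integer less than $p$. Stability means slope stability. We write $H^i(X,V)$ for the hypercohomology of the complex $(V\otimes\Omega_X^\bullet,\nabla)$ of a $\lambda$-connection $V$.

\subsection{Inverse Cartier Transform}

A Higgs field has \emph{level} $\leq\ell$ if $\theta(\partial_0)\cdots\theta(\partial_\ell)=0$ for all local vector fields $\partial_j$. As in \cite{LSZ19}, we identify $X$ with its Frobenius twist as a scheme. The inverse Cartier transform then takes Higgs bundles on $X$ to flat bundles on $X$, and it is semilinear with respect to the Frobenius of $k$. We use the following two facts about it.

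\begin{thm}[Ogus--Vologodsky]\label{thm_OV}\
\begin{enumerate}
\item There is an exact, fully faithful, rank preserving semilinear functor $C^{-1}$ from Higgs bundles of level $\leq p-1$ to flat bundles. It multiplies degrees by $p$ and sends $(\sO_X,0)$ to $(\sO_X,d)$.
\item Suppose that $\ell+\dim X<p$. For $E$ of level $\leq\ell$, the Higgs complex of $E$ and the Frobenius direct image of the de Rham complex of $C^{-1}E$ are joined by quasi-isomorphisms of complexes which are functorial in $E$.
\end{enumerate}
\end{thm}

For (1) see \cite[Theorem 2.8]{OV} or \cite{LSZ15}. Part (2) is \cite[Theorem 2.26 and Corollary 2.27]{OV}, applied with the filtration by the kernels of the powers of the $p$-curvature.

\subsection{Periodic Limits}

A \emph{Hodge filtration} of a $\lambda$-connection is a finite decreasing filtration by subbundles, indexed by $\mathbb Z$, with $\nabla\Fil^i\subset\Fil^{i-1}\otimes\Omega_X$. A \emph{graded Higgs bundle} is a Higgs bundle $S=\bigoplus S^i$ with $\theta(S^i)\subset S^{i-1}\otimes\Omega_X$. Its \emph{shifts} are given by $S(m)^i=S^{i-m}$. If $S$ is stable, its grading is unique up to shift, and the degrees which occur form an interval with at most $\rk S$ elements.

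\begin{defn}
A graded Higgs bundle $S_0$ of rank at most $r$ is \emph{stable periodic} if there are stable graded Higgs bundles $S_0,S_1,\dots,S_f\cong S_0$, with $f\geq1$, such that each $S_{i+1}$ is the graded bundle of a Hodge filtration on $C^{-1}S_i$.
\end{defn}

Such a bundle has degree zero. Moreover, $S_i$ determines $S_{i+1}$ up to shift. Indeed, given two Hodge filtrations of one flat bundle, take the largest $m$ with $\Fil_1^i\subset\Fil_2^{i+m}$ for all $i$. The identity then induces a nonzero map between the graded Higgs bundles, and it is an isomorphism if both are stable.

Let $\mathcal P$ be the set of stable periodic bundles of rank at most $r$, up to isomorphism and shift. For $a\in\mathcal P$ fix a representative $S_a$, with rank $r_a$ and interval of degrees $[m_a^-,m_a^+]$. Passing to the next term of the flow is a permutation $\sigma$ of $\mathcal P$ which has finite orbits and preserves ranks. Put
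\[
V_{\sigma(a)}=C^{-1}S_a ,
\]
and fix on each $V_a$ a Hodge filtration and an identification $\Gr V_a=S_a$. The index of the trivial line bundle is denoted by $o$. We place $S_o$ in degree zero, and $V_o=(\sO_X,d)$.

\begin{defn}\label{defn_limit}
Let $\Sigma\subset\mathcal P$. A $\lambda$-connection $V$ has \emph{limit in $\Sigma$} if it has a Hodge filtration such that $\Gr V$ is a successive extension, as a graded Higgs bundle, of shifts $S_{a_1}(n_1),\dots,S_{a_s}(n_s)$ with all $a_j\in\Sigma$. Its limit is then $\bigoplus_jS_{a_j}$. When $\Sigma=\mathcal P$ we say that $V$ has \emph{periodic limit}.
\end{defn}

\begin{rem}
Let $V$ be semistable of rank at most $r$, with vanishing Chern classes. By \cite[Theorems 2.1 and 2.2]{La19}, the graded sheaf in Theorem \ref{thm_fil} and its stable factors are locally free. So the only restriction imposed on such a $V$ is that these factors be periodic.
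\end{rem}

\subsection{A Splitting Criterion}

A \emph{filtered structure} $A$ consists of finitely many finite dimensional vector spaces $A_i$ with finite increasing filtrations, together with finitely many linear and bilinear maps between them which respect the filtrations. Its associated graded $\Gr A$ is again a filtered structure. Let $\Aut(A)\subset\prod\mathrm{GL}(A_i)$ be the algebraic group which preserves the given maps. Its elements are \emph{not} required to preserve the filtrations.

The second half of the following proof is the argument of Bate, Martin, R\"ohrle and Tange \cite[Theorem 3.3]{BMRT}.

\begin{lem}\label{lem_orbit}
If $\dim\Aut(A)=\dim\Aut(\Gr A)$, there is an isomorphism of filtered structures $A\to\Gr A$ which induces the identity on associated graded spaces.
\end{lem}

\begin{proof}
Split the filtrations as vector spaces. Then $A$ and $\Gr A$ are two points $\mu$ and $\mu_0$ of a representation of $G=\prod\mathrm{GL}(A_i)$. Let $\chi(t)\in G$ act by $t^{-w}$ in weight $w$. It fixes $\mu_0$, and $\lim_{t\to0}\chi(t)\mu=\mu_0$. Thus $G\mu_0$ lies in the closure of $G\mu$. The two orbits have the same dimension, so they coincide.

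Let $U\subset G$ consist of the elements $u$ such that $u-1$ strictly lowers weights, and let $P\subset G$ consist of the elements which do not lower weights. The set $UP$ is open in $G$, so $UP\mu_0$ is an open neighborhood of $\mu_0$ in its orbit. It therefore contains $\chi(t)\mu$ for some $t$. Since $\chi$ normalizes $U$ and $P$, we can write $\mu=uq\mu_0$ with $u\in U$ and $q\in P$.

Put $\nu=q\mu_0=u^{-1}\mu$. The second expression shows that $\chi(t)\nu\to\mu_0$ as $t\to0$. The first shows that $\chi(t)\nu$ has a limit as $t\to\infty$. A morphism from $\mathbb P^1$ to an affine space is constant, so $\nu=\mu_0$. Hence $u^{-1}$ is the required isomorphism.
\end{proof}

\section{Quiver Description of $\lambda$-connections}\label{sect_quiver}

In this section $\Sigma\subset\mathcal P$ is a finite set containing $o$, and $\lambda\in\{0,1\}$. We describe the $\lambda$-connections with limit in $\Sigma$ by a quiver with relations (Proposition \ref{prop_dict}). The construction is Kuranishi's, as in \cite{GM}, in the noncommutative form found in \cite{Se}. Here its convergence comes from the Hodge filtration.

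\subsection{The \v Cech Algebra and Its Quiver}

Fix a finite ordered affine open cover of $X$. Let $K_1$ be the total \v Cech complex of the de Rham complex of $\mathcal End(\bigoplus_{a\in\Sigma}V_a)$. Composition and cup product make it an associative differential graded algebra. It has closed idempotents $e_a$, and $e_bK_1e_a$ is the complex attached to $\mathcal Hom(V_a,V_b)$. It carries the finite multiplicative filtration
\[
F^w(\mathcal End\otimes\Omega^q_X)=\Fil^{w-q}\mathcal End\otimes\Omega_X^q .
\]
The associated graded algebra $K_0=\Gr K_1$ is the corresponding algebra for the Higgs bundles $S_a$. We regard it as filtered by its grading. When both cases are treated together we write $K$ for $K_\lambda$, and $V_a$ is to be read as $S_a$ if $\lambda=0$.

\begin{lem}\label{lem_contr}
There are decompositions of filtered vector spaces
\[
K_1^i=B^i\oplus H^i\oplus C^i,
\]
compatible with the blocks $e_bK_1e_a$, such that $d:C^i\to B^{i+1}$ is a filtered isomorphism, $dH^i\subset H^{i+1}$, the differential of $\Gr H$ is zero, and $H^0=\bigoplus ke_a$.
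\end{lem}

\begin{proof}
Decompose each graded piece of each block of $K_0$ into boundaries, representatives of cohomology, and a complement of the cycles. By stability, $H^0(K_0)=\bigoplus ke_a$. Lift the last two summands to filtered subspaces $H^i,C^i\subset K_1^i$, lifting $e_a$ to itself, and put $B^{i+1}=dC^i$. This gives a filtered decomposition.

Let $h$ be the inverse of $d:C\to B$ on $B$, and zero on $H\oplus C$. Replace $H$ by $(1-hd)H$. This changes neither $\Gr H$ nor $H\oplus C$, and now $dH\subset H\oplus C$. It follows that a closed element of $H\oplus C$ has no component in $C$. Hence $dH\subset H$.
\end{proof}

We make these choices once for each pair $(a,b)$ in $\mathcal P$, and use their associated graded for $K_0$. Let $\pi$ be the projection onto the finite dimensional subcomplex $H$. The maps $h$ and $\pi$ preserve $F$, the map $\pi$ commutes with $d$, and $hd$ is the projection onto $C$. Choose a basis of each $e_bH^ie_a$ adapted to $F$, and let $w(x)$ be the filtration degree of a basis vector $x$.

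Our quiver has vertex set $\Sigma$. It has one arrow $t_x:a\to b$, of \emph{weight} $w(x)$, for each basis vector $x$ of $e_bH^1e_a$. Note that
\begin{equation}\label{eq_arrow}
m_b^--m_a^+\ \leq\ w(t_x)\ \leq\ m_b^+-m_a^-+1 .
\end{equation}
Let $T$ be the path algebra, so that $e_bTe_a$ is spanned by the paths from $a$ to $b$. The weight $w(\gamma)$ of a path $\gamma$ is the sum of the weights of its arrows.

Put $\xi=\sum_x x\otimes t_x$. The equations
\begin{equation}\label{eq_alpha}
\alpha=\xi-h(\alpha^2),\qquad \kappa=d\xi+\pi(\alpha^2)
\end{equation}
define, by induction on the length of paths, formal series
\[
\alpha=\sum_\gamma \alpha_\gamma\otimes\gamma,\qquad \kappa=\sum_y y\otimes\kappa_y .
\]
Here $\gamma$ runs over the nontrivial paths, $y$ runs over the basis of $H^2$, and each $\kappa_y$ is a formal combination of nontrivial paths. We call the $\kappa_y$ the \emph{$\lambda$-relations}. The same induction gives the following facts.

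\begin{lem}\label{lem_top}
We have $\alpha_\gamma\in F^{w(\gamma)}K^1$, and every path occurring in $\kappa_y$ has weight at most $w(y)$. The element $\alpha_\gamma$ for $\lambda=0$ is the class in $\Gr^{w(\gamma)}$ of the one for $\lambda=1$. The relation $\kappa_y$ for $\lambda=0$ is the part of weight $w(y)$ of the one for $\lambda=1$. \qed
\end{lem}

\subsection{Admissible Representations}

Representations $M=\bigoplus M_a$ of the quiver are always finite dimensional. We put $\rk M=\sum r_a\dim M_a$.

\begin{defn}
A \emph{weighting} of $M$ consists of an ordered basis $v_1,\dots,v_s$, with $v_j\in M_{a_j}$, and integers $n_1,\dots,n_s$, subject to the following condition. Whenever an arrow $t$ has a nonzero matrix coefficient from $v_j$ to $v_{j'}$, the \emph{excess}
\[
w(t)+n_{j'}-n_j
\]
is either positive, or is zero and $j'>j$. We call $M$ \emph{admissible} if it has a weighting.
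\end{defn}

Nilpotent representations are admissible, as one sees by taking a triangular basis and rapidly increasing $n_j$. An admissible representation need not be nilpotent, since a loop of positive weight may have nonzero diagonal entries.

For two representations put
\[
K(M,M')=\bigoplus_{a,b} e_bKe_a\otimes\Hom(M_a,M'_b).
\]
Given weightings, we assign to $v_j$ the degree $n_j+j/s$, and similarly for $M'$. The tensor product filtration on $K(M,M')$ is finite and indexed by rational numbers. The condition on a weighting says exactly that the value $\xi_M$ of $\xi$ on $M$ lies in $F^{>0}K(M,M)$. Hence the series $\alpha$ and $\kappa_y$ have only finitely many nonzero terms on $M$. We write $\alpha_M$ for the value of $\alpha$.

The algebra $K(M,M)$ is the \v Cech algebra of $V_M=\bigoplus V_a\otimes M_a$. A degree one element $\beta\in F^{>0}$ consists of unipotent changes of the gluing maps of $V_M$ and changes of its local $\lambda$-connections. These data define a $\lambda$-connection exactly when $d\beta+\beta^2=0$. The horizontal maps between the $\lambda$-connections given by $\beta$ and $\beta'$ are the degree zero elements $f$ with $df=f\beta-\beta'f$.

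\begin{prop}\label{prop_dict}
If $M$ is admissible and satisfies the $\lambda$-relations, then $\alpha_M$ defines a $\lambda$-connection $\bV_\lambda(M)$ of rank $\rk M$ with limit $\bigoplus S_a\otimes M_a$. The functor $\bV_\lambda$ is an equivalence from the category of these representations to the category of $\lambda$-connections with limit in $\Sigma$. It preserves and reflects short exact sequences. A successive extension of $s$ of the $V_a$ comes from a nilpotent representation of dimension $s$.
\end{prop}

\begin{proof}
\emph{Integrability.} Write $\alpha=\alpha_M$ and $R=d\alpha+\alpha^2$. By \eqref{eq_alpha} we have $hR=0$ and $\pi R=\kappa_M=0$. So $R$ lies in the summand $C$, and
\[
R=h\,dR=h(R\alpha-\alpha R).
\]
Since $\alpha\in F^{>0}$ and the filtration is finite, $R=0$.

\emph{The limit.} Filter $V_M$ by $\Fil^i=\bigoplus_j\Fil^{i-n_j}V_{a_j}\otimes v_j$. Because $\alpha\in F^{>0}$, this gives a Hodge filtration of $\bV_\lambda(M)$, and on its graded bundle $\alpha$ is strictly triangular in the index $j$. The graded bundle is therefore a successive extension of the $S_{a_j}(n_j)$.

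\emph{Full faithfulness.} A morphism of representations intertwines $\alpha_M$ and $\alpha_{M'}$. Conversely, let $df=f\alpha_M-\alpha_{M'}f$. Write $f=f_0+f_1$, with $f_0=\pi f\in\bigoplus\Hom(M_a,M'_a)$ and $f_1=h\,df$. Multiplication by $f_0$ commutes with $h$, and $h$ kills $\alpha_M$ and $\alpha_{M'}$. Thus
\[
f_1=h(f_1\alpha_M-\alpha_{M'}f_1),
\]
which forces $f_1=0$. Applying $\pi$ to $f_0\alpha_M=\alpha_{M'}f_0$ shows that $f_0$ commutes with the arrows.

\emph{Essential surjectivity.} Let $V$ be as in Definition \ref{defn_limit}, and write
\[
\Gr V=G_1\supset\dots\supset G_{s+1}=0,\qquad G_j/G_{j+1}=S_{a_j}(n_j).
\]
Define $F^{i+j/s}V$ as the inverse image of $G_j\cap\Gr^iV$ in $\Fil^iV$. Let $M$ be the vector space with basis $v_j\in M_{a_j}$, where $v_j$ has degree $n_j+j/s$. Then $V$ and $V_M$ have the same graded Higgs bundle for these rational filtrations. On each open set of the cover, lift this identification to a filtered isomorphism of vector bundles. This presents $V$ by an element $\beta\in F^{>0}K(M,M)$ with $d\beta+\beta^2=0$.

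If $u=h\beta$ lies in $F^\epsilon$, the gauge transformation $1+u$ replaces $\beta$ by $\beta-du$ modulo $F^{\epsilon+1/s}$. Afterwards $h\beta\in F^{\epsilon+1/s}$. After finitely many steps we have $h\beta=0$. Applying $h$ and $\pi$ to $d\beta+\beta^2=0$ now gives
\[
\beta=\pi\beta-h(\beta^2),\qquad d\pi\beta+\pi(\beta^2)=0 .
\]
Define the action of the arrows on $M$ by $\xi_M=\pi\beta$. Then $M$ is admissible, $\beta=\alpha_M$, and the $\lambda$-relations hold.

If $V$ is a successive extension of the $V_a$, we can take $\beta$ to be strictly triangular from the start. The gauge transformations above preserve this property, so $M$ is nilpotent. Finally, the assertion on exact sequences holds because $\bV_\lambda(M)$ is functorially equal to $V_M$, as a vector bundle, on each open set of the cover.
\end{proof}

\subsection{Cohomology}

The \v Cech complex of $\bV_\lambda(M)$ is $\bigoplus_a e_aKe_o\otimes M_a$, with differential $d+\alpha_M$. The operator $h\alpha_M$ is nilpotent. By the homological perturbation lemma, this complex is homotopy equivalent, functorially in $M$, to
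\begin{equation}\label{eq_N}
N_\lambda(M)=\bigoplus_a e_aHe_o\otimes M_a,\qquad \delta=d+\pi\alpha_M(1+h\alpha_M)^{-1}.
\end{equation}
In the chosen bases we have $\delta(z\otimes v)=\sum_{z'}z'\otimes\delta_{z'z}v$, where the $\delta_{z'z}$ are formal combinations of paths which do not depend on $M$. By Lemma \ref{lem_top}, the paths in $\delta_{z'z}$ have weight at most $w(z')-w(z)$, and the series for $\lambda=0$ is the part of exactly that weight of the series for $\lambda=1$. For basis vectors $z\in e_aHe_o$ and $z'\in e_bHe_o$ of any cohomological degrees,
\begin{equation}\label{eq_coh}
w(z')-w(z)\leq m_b^+-m_a^-+\dim X .
\end{equation}

\section{Splitting of the Hodge Filtration}\label{sect_split}

In this section $\Sigma$ is finite, contains $o$, and is stable under $\sigma$. We prove that the $1$-relations become equivalent to the $0$-relations after a truncation (Theorem \ref{thm_split}). Here and in \S\ref{sect_main} we work in one of two cases:
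\begin{enumerate}
\item[I.] $n=2$ and $p>r(r+2)$;
\item[II.] $n=\max(2,\dim X)$ and $p\geq r(r+n)+n$.
\end{enumerate}
In both cases we put $c=r(r+n)$, so that $c\leq p$. All statements about the complexes $N_\lambda$ refer to Case II only.

\subsection{Definition and Basic Properties}

The \emph{cost} of a path $a_0\to a_1\to\dots\to a_m$ is $r_{a_0}+\dots+r_{a_m}$. The paths of cost greater than $c$ span a two-sided ideal $I\subset T$ of finite codimension.

\begin{defn}
The algebra $\Lambda_\lambda$ is the quotient of $T/I$ by the $\lambda$-relations. It has the increasing filtration in which $W_m$ is spanned by the paths of weight at most $m$. In Case II we put $N_\lambda=N_\lambda(\Lambda_\lambda)$, and filter it by giving $z\otimes\gamma$ the weight $w(\gamma)-w(z)$.
\end{defn}

The radical of $\Lambda_\lambda$ is spanned by the nontrivial paths. The left module $\Lambda_\lambda$ is a nilpotent representation satisfying the $\lambda$-relations. Thus $N_\lambda$ is defined, and it is a bounded complex of finitely generated projective right $\Lambda_\lambda$-modules whose differential respects the filtration. Both $\Lambda_0$ and $N_0$ are graded by weight. By Lemma \ref{lem_top} there is a surjection
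\begin{equation}\label{eq_surj}
\Lambda_0\twoheadrightarrow\Gr\Lambda_1 .
\end{equation}

\begin{lem}\label{lem_level}
The Higgs bundle $\bV_0(\Lambda_0)$ has level $\leq c-1$.
\end{lem}

\begin{proof}
On an open set of the cover, the Higgs field has the form $\theta\otimes1+\sum_\gamma A_\gamma\otimes\gamma$. Here $\theta$ is the Higgs field of $\bigoplus S_a$, and the paths $\gamma$ are nontrivial. Expand a product of $c$ components of this field. A monomial consists of $m$ factors involving paths $\gamma_1,\dots,\gamma_m$, and of $m+1$ strings of components of $\theta$. These strings have lengths $l_0,\dots,l_m$ and act on the bundles $S_{a_0},\dots,S_{a_m}$ at the endpoints of the $\gamma_i$.

If the monomial is nonzero, then $l_i\leq r_{a_i}-1$ for all $i$, and hence
\[
c=m+\sum_i l_i<\sum_i r_{a_i}.
\]
But then the composite of the $\gamma_i$ lies in $I$, and the monomial vanishes.
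\end{proof}

\subsection{The Splitting}

\begin{prop}\label{prop_cartier}
There is a ring isomorphism $\rho:\Lambda_1\to\Lambda_0$, semilinear for an automorphism of $k$, with $\rho(e_{\sigma(a)})=e_a$. The map \eqref{eq_surj} is an isomorphism. In Case II we also have $\Gr N_1=N_0$, and there is a $\rho$-linear isomorphism of complexes $N_1\cong N_0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem_level} we may apply $C^{-1}$ to $\bV_0(\Lambda_0e_a)$. This Higgs bundle is a successive extension of the $S_b$, so its transform is a successive extension of the $V_{\sigma(b)}$. Proposition \ref{prop_dict} gives nilpotent representations $Q_a$, satisfying the $1$-relations, with
\[
\bV_1(Q_{\sigma(a)})\cong C^{-1}\bV_0(\Lambda_0e_a).
\]
Put $Q=\bigoplus Q_a$. Then $\dim Q=\dim\Lambda_0$. Since $\bV_0$, $\bV_1$ and $C^{-1}$ are fully faithful, there is a semilinear isomorphism $\End(Q)^{\rm op}\cong\Lambda_0$. For the same reason, the space of maps from $Q_a$ to the one-dimensional nilpotent representation at $b$ has dimension one if $a=b$, and zero otherwise. So $Q_a$ is generated by a vector $q_a\in e_aQ_a$, and $Q$ is generated by $q=\sum q_a$.

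Evaluation at $q$ is an injection $\End(Q)\to Q$, and hence a bijection by dimension. For $y\in T$ let $\rho(y)$ be the endomorphism of $Q$ which sends $q$ to $yq$. This defines a surjective ring homomorphism
\[
\rho:T\longrightarrow\End(Q)^{\rm op}\cong\Lambda_0
\]
with $\rho(e_{\sigma(a)})=e_a$. As $Q$ is nilpotent, $\rho$ sends the arrows into the radical. Since $\sigma$ preserves ranks, $\rho$ therefore sends each path to a combination of paths of at least the same cost. It follows that $\rho$ kills $I$. It also kills the $1$-relations, because they hold on $Q$. We obtain a surjection $\Lambda_1\to\Lambda_0$. By \eqref{eq_surj} we have $\dim\Lambda_1\leq\dim\Lambda_0$, so both surjections are bijective. In particular $Q\cong\Lambda_1$.

In Case II, the equality $\Gr N_1=N_0$ now follows from the description of $\delta$ after \eqref{eq_N}. We have $c-1+\dim X<p$, so Theorem \ref{thm_OV}(2) applies to $\bV_0(\Lambda_0)$. By functoriality, $N_1$ and $N_0$ are quasi-isomorphic as complexes of right modules, the two rings being identified by $\rho$. Being bounded complexes of projective modules, they are homotopy equivalent. The complex $N_0$ is minimal, since the entries of its differential lie in the radical. Hence $N_1$ is the direct sum of $N_0$ and a contractible complex. The latter is zero, because $\dim N_1=\dim N_0$.
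\end{proof}

The isomorphism $\rho$ permutes the vertices, is not linear, and need not respect the filtrations. The next theorem removes all three defects.

\begin{thm}\label{thm_split}
There is an isomorphism of filtered $k$-algebras $\Phi:\Lambda_1\to\Lambda_0$ which fixes each $e_a$ and induces the identity on $\Gr\Lambda_1=\Lambda_0$. In Case II it can be chosen together with a filtered $\Phi$-linear isomorphism of complexes $u:N_1\to N_0$ which induces the identity on $\Gr N_1=N_0$.
\end{thm}

\begin{proof}
Let $A$ be the filtered structure formed by the spaces $e_b\Lambda_1e_a$ and their products. In Case II add the spaces $N_1^ie_a$, their differentials, and the module structure. By Proposition \ref{prop_cartier}, $\Gr A$ is the corresponding structure for $\lambda=0$. By the same proposition, once the filtrations are forgotten, $\Gr A$ is obtained from $A$ by permuting the indices and extending scalars along an automorphism of $k$. Neither operation changes the dimension of the automorphism group. Now apply Lemma \ref{lem_orbit}.
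\end{proof}

We shall need these splittings to be compatible as $\Sigma$ grows. For $\Sigma\subset\Sigma'$, the algebras attached to $\Sigma$ are the quotients of those attached to $\Sigma'$ by the idempotents $e_a$ with $a\notin\Sigma$. The complexes are obtained by base change. So a splitting for $\Sigma'$ induces one for $\Sigma$.

\begin{lem}\label{lem_compatible}
The splittings in Theorem \ref{thm_split} can be chosen compatibly for all finite $\sigma$-stable sets $\Sigma\subset\mathcal P$ containing $o$.
\end{lem}

\begin{proof}
The splittings for $\Sigma$ form a nonempty principal homogeneous space under an algebraic group, namely the group of filtered automorphisms of $\Gr A$ which induce the identity on the associated graded. The transition maps are equivariant for homomorphisms of algebraic groups.

In each of these spaces consider the orbits of closed subgroups, together with the empty set. This class of subsets satisfies the descending chain condition. It is stable under intersections and under images by the transition maps, and it contains the fibers of those maps. A directed inverse system of nonempty sets with such classes of subsets has nonempty limit \cite[Chapter III, \S7.4, Theorem 1]{Bou}.
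\end{proof}

\section{The Correspondence and Its Applications}\label{sect_main}

In this section we apply the splitting $\Phi$ to representations which are not nilpotent. We keep the notation of \S\ref{sect_split}.

\subsection{Short Elements}

\begin{defn}
An element of $e_bTe_a$ is \emph{short} if it is a combination of paths of weight at most $m_b^+-m_a^-+n$. An element of $e_b\Lambda_\lambda e_a$ is \emph{short} if it is the image of a short element.
\end{defn}

The arrows are short by \eqref{eq_arrow}. The paths occurring in the relations are short, since a basis vector of $e_bH^2e_a$ has degree at most $m_b^+-m_a^-+2$. Shortness bounds the weight of a path, but not its length.

\begin{lem}\label{lem_short}
Let $M$ be admissible with $\rk M\leq r$. Then every short path of cost greater than $c$ acts on $M$ by zero.
\end{lem}

\begin{proof}
Choose a weighting, and let $J_j=[m^-_{a_j}+n_j,\,m^+_{a_j}+n_j]\cap\mathbb Z$. We first arrange that $\bigcup J_j$ is an interval. Suppose that it omits an integer lying between two of its elements. Call an index $j$ upper or lower according to the side on which $J_j$ lies. By \eqref{eq_arrow}, an arrow from an upper to a lower index has negative excess, so its coefficient vanishes. An arrow from a lower to an upper index has excess at least $2$. We may therefore decrease all upper $n_j$ by one and still have a weighting. After finitely many such steps, $\bigcup J_j$ is an interval with at most $r$ elements.

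Let $\gamma$ be a short path which does not act by zero. Then there are indices $j_0,\dots,j_m$ such that the successive arrows of $\gamma$ have nonzero coefficients from $v_{j_{i-1}}$ to $v_{j_i}$. The excesses of these steps are nonnegative integers, and their sum is
\[
w(\gamma)+n_{j_m}-n_{j_0}\ \leq\ \max J_{j_m}-\min J_{j_0}+n\ \leq\ r-1+n .
\]
Cut the sequence $j_0,\dots,j_m$ at the steps of positive excess. This leaves at most $r+n$ pieces, and each piece is strictly increasing. Each piece thus contributes at most $\sum_jr_{a_j}\leq r$ to the cost of $\gamma$. The cost is therefore at most $r(r+n)=c$.
\end{proof}

\begin{lem}\label{lem_action}
Let $M$ be admissible with $\rk M\leq r$, and suppose that it satisfies the $\lambda$-relations. Then the action on $M$ of a short element of $T$ depends only on its image in $\Lambda_\lambda$.
\end{lem}

\begin{proof}
Let $f\in e_bTe_a$ be short, with image zero in $\Lambda_\lambda$. If $f\notin I$, let $m$ be the largest weight occurring in $f$ modulo $I$. The component of weight $m$ vanishes in $\Gr\Lambda_\lambda=\Lambda_0$. Modulo $I$ it is therefore a combination of products $\gamma\kappa_y\gamma'$, formed with the $0$-relations, where $w(\gamma)+w(y)+w(\gamma')=m$. Subtract from $f$ the same combination formed with the $\lambda$-relations. This introduces only short paths, and it lowers $m$.

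Only finitely many weights occur in $T/I$, so the process stops. It expresses $f$ as a finite combination of products $\gamma\kappa_y\gamma'$, plus a formal combination of short paths of cost greater than $c$. The first part acts by zero because $M$ satisfies the relations. The second acts by zero by Lemma \ref{lem_short}.
\end{proof}

\subsection{The Equivalence of Categories}

\begin{thm}\label{thm_main}
In Cases I and II there is a $k$-linear equivalence
\[
\mathcal S:\Conn^{\rm per}_{0,r}\longrightarrow\Conn^{\rm per}_{1,r}
\]
with the following properties.
\begin{enumerate}
\item It preserves ranks and limits, and it preserves and reflects short exact sequences.
\item For each $E$ there is a family of $\lambda$-connections on $X$, parametrized by $\lambda\in\mathbb A^1$, with fibers $E$ at $0$ and $\mathcal S(E)$ at $1$.
\item In Case II there are isomorphisms $H^i(X,E)\cong H^i(X,\mathcal S(E))$ for all $i$, functorial in $E$.
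\end{enumerate}
\end{thm}

\begin{proof}
First fix $\Sigma$. For each arrow $t:a\to b$ choose a lift $\varphi(t)\in e_bTe_a$ of $\Phi(t)$ of the form
\begin{equation}\label{eq_phi}
\varphi(t)=t+(\text{paths of weight less than }w(t)).
\end{equation}
No trivial path occurs, because $\Phi$ preserves the radical. Extend $\varphi$ to an algebra endomorphism of $T$ fixing the $e_a$. It does not raise weights, so it takes a short element $f$ to a short lift of $\Phi(f)$.

Let $M$ be admissible, of rank at most $r$, and suppose that it satisfies the $0$-relations. Define $\Phi^*M$ by letting each arrow $t$ act on the spaces $M_a$ through $\varphi(t)$. By Lemma \ref{lem_action}, this does not depend on the lifts, and
\begin{equation}\label{eq_action}
\text{a short element $f$ acts on $\Phi^*M$ as $\Phi(f)$ acts on $M$.}
\end{equation}

A weighting of $M$ is also a weighting of $\Phi^*M$. Indeed, if a nontrivial path $\gamma$ has a nonzero coefficient from $v_j$ to $v_{j'}$, then
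\[
w(\gamma)+(n_{j'}+j'/s)-(n_j+j/s)>0,
\]
and the paths in $\varphi(t)$ have $w(\gamma)\leq w(t)$. So Lemma \ref{lem_short} applies to $\Phi^*M$, and in evaluating a $1$-relation on it we may drop the paths of cost greater than $c$. What remains is a short element which vanishes in $\Lambda_1$. By \eqref{eq_action}, $\Phi^*M$ satisfies the $1$-relations.

Thus $\Phi^*$ is a functor, given by the identity on underlying vector spaces and linear maps. The same construction applies to $\Phi^{-1}$, and \eqref{eq_action} shows that the two functors are inverse to each other. Put
\[
\mathcal S(\bV_0(M))=\bV_1(\Phi^*M).
\]
By Proposition \ref{prop_dict}, this is an equivalence between the objects of rank at most $r$ with limit in $\Sigma$, and it satisfies (1). The orbits of $\sigma$ are finite, so every object has limit in some allowed $\Sigma$. With the splittings of Lemma \ref{lem_compatible}, the functors for different $\Sigma$ agree. This gives the equivalence.

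For (3), write $u(z\otimes1)=\sum z'\otimes u_{z'z}$. As $u$ is filtered, $u_{z'z}$ has a lift to $T$ of weight at most $w(z')-w(z)$. The same holds for the entries of the inverse matrix and of the two differentials. A product of two such matrices again has this property, so by \eqref{eq_coh} its entries are short. By Lemma \ref{lem_action} and \eqref{eq_action}, the identities which say that $u$ is invertible and commutes with the differentials therefore hold on $M$. Hence
\[
N_1(\Phi^*M)\longrightarrow N_0(M),\qquad z\otimes v\longmapsto\sum_{z'}z'\otimes u_{z'z}v,
\]
is an isomorphism of complexes. It is functorial in $M$ and compatible with enlarging $\Sigma$. This proves (3).

For (2), let $\hbar\in k^\times$, and let $M_\hbar$ be obtained from $M$ by multiplying each arrow $t$ by $\hbar^{-w(t)}$. It has the same weightings, and it satisfies the $0$-relations because they are homogeneous. Write $\varphi(\gamma)=\sum_{\gamma'}b_{\gamma\gamma'}\gamma'$. The flat bundle $\bV_1(\Phi^*M_\hbar)$ is given by the finite sum
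\[
\beta(\hbar)=\sum_{\gamma,\gamma'}b_{\gamma\gamma'}\,\hbar^{-w(\gamma')}\alpha_\gamma\otimes\gamma'|_M .
\]
So $d\beta+\beta^2=0$ identically in $\hbar$. Since $\alpha_\gamma\in F^{w(\gamma)}\subset F^{w(\gamma')}$, the coefficients of $\beta$ lie in the Rees algebra $\sum_w\hbar^{-w}F^wK_1[\hbar]$.

After $q$-forms are multiplied by $\hbar^q$, this Rees algebra is the \v Cech algebra of the Rees bundles $\sum_i\hbar^{-i}\Fil^iV_a[\hbar]$ with their $\hbar$-connections $\hbar\nabla$. Thus $\beta$, which is nilpotent, defines an $\hbar$-connection on $X\times\mathbb A^1$. Its fiber at $1$ is $\bV_1(\Phi^*M)$. By \eqref{eq_phi} and Lemma \ref{lem_top}, its fiber at $0$ is $\bV_0(M)$.
\end{proof}

\begin{rem}
The proof uses nothing about $C^{-1}$ beyond Theorem \ref{thm_OV}. If the polarized variety $X$ is defined over $k_0\subset k$, we may therefore replace $C^{-1}$ by $\tau^*C^{-1}$, for any $\tau\in\Aut(k/k_0)$, in the definition of periodicity. So the theorem also covers a stable limit $S$ whose successor in the flow is stable and conjugate to $S$ over $k_0$. This happens when both are generic members of the same irreducible family over $k_0$.
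\end{rem}

\subsection{Applications to Differential Forms}

Let $(E,\theta)$ have rank less than $p$. Over a finite separable extension $\mathbb K$ of $k(X)$, the generic fiber of $E$ is a sum of joint generalized eigenspaces of $\theta$. The eigenvalues are elements of $\Omega_{\mathbb K/k}$, which we call the \emph{eigenforms} of $\theta$.

\begin{cor}\label{cor_closed}
If $p>r(r+2)$, the eigenforms of every object of $\Conn^{\rm per}_{0,r}$ are closed.
\end{cor}

\begin{proof}
Trivialize the family of Theorem \ref{thm_main}(2) over $\mathbb K[\lambda]/(\lambda^2)$, by a basis whose reduction is adapted to the generalized eigenspaces. The $\lambda$-connection has the form $\lambda d+\theta+\lambda A$, and integrability gives
\[
d\theta+\theta\wedge A+A\wedge\theta=0 .
\]
Take the trace on the diagonal block of an eigenform $\omega$ of multiplicity $m$. We get $m\,d\omega=0$, and $0<m<p$.
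\end{proof}

\begin{cor}\label{cor_twisted}
Suppose that $p\geq r(r+n)+n$, where $n=\max(2,\dim X)$. Let $\theta$ be an $r\times r$ matrix of global $1$-forms with $\theta\wedge\theta=0$. Then $d+\theta$ is integrable, and
\[
H^i_{\rm dR}(X,\sO_X^r,d+\theta)\cong H^i_{\rm Dol}(X,\sO_X^r,\theta)\qquad\text{for all } i.
\]
\end{cor}

\begin{proof}
Take $\Sigma=\{o\}$. The arrows have weight $0$ or $1$, and the basis vectors of $H^1$ of degree $1$ form a basis of $H^0(X,\Omega_X)$. Define a representation on $M=k^r$ by $\xi_M=\theta$, so that the arrows of weight $0$ act by zero. It is admissible, with all $n_j=0$. Since $\xi_M^2=0$, we have $\alpha_M=\theta$ for both values of $\lambda$, and the $0$-relations hold. The correction terms in \eqref{eq_phi} involve only arrows of weight $0$, so $\Phi^*M=M$. Therefore $\mathcal S(\sO_X^r,\theta)=(\sO_X^r,d+\theta)$, and Theorem \ref{thm_main}(3) applies.
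\end{proof}

\subsection{A Limit Which Is Not Periodic}\label{subsect_ex}

We justify Example \ref{ex_intro}. By the Godeaux--Serre construction for the group scheme $\mu_p$ \cite[\S4.2]{Ra}, there is a smooth projective scheme over $W(k)$ whose special fiber $X$ has $\mathrm{Pic}^\tau(X)\cong\mathbb Z/p$. Let $L$ be a generator, and suppose that it has an integrable connection $\nabla$.

The $p$-curvature of $\nabla$ is the Frobenius pullback of a global $1$-form. All global $1$-forms $\eta$ on $X$ are closed by \cite{DI}. Replacing $\nabla$ by $\nabla+\eta$ adds $\eta-\mathcal C\eta$ to the form giving the $p$-curvature, where $\mathcal C$ is the Cartier operator. As $\mathcal C$ is $p^{-1}$-linear and $k$ is algebraically closed, $1-\mathcal C$ is surjective on $H^0(X,\Omega_X)$. We may thus assume that the $p$-curvature vanishes.

By Cartier descent, $L\cong L_1^{\otimes p}$ for some line bundle $L_1$. But $L_1$ is torsion, so it lies in $\mathrm{Pic}^\tau(X)$ and its $p$-th power is trivial. This is a contradiction. Since the limit of a flat line bundle is its underlying line bundle with zero Higgs field, no flat bundle has limit $(L,0)$.

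\end{document}
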